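\documentclass[11pt, leqno]{amsart}
\numberwithin{equation}{section}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\n}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
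\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Subconvexity for Weyl group multiple Dirichlet series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Whittaker coefficients of Borel Eisenstein series on the $n$-fold cover of any simply connected Chevalley group, uniformly in all spectral parameters and in character twists. In simply laced type this gives the bound $C^{1/(2n-2)-\delta}$ for a Weyl group multiple Dirichlet series of any rank and analytic conductor $C$. The bound is subconvex for all $n\geq 3$, it is stronger than a Weyl bound for $n\geq 4$, and it approaches the Lindel\"of hypothesis as $n$ grows. As an application we show that smoothed sums of $n$-th order Gau{\ss} sums over primes are $O(X^{5/6-\delta})$ for $n=5$ and all $n\geq 7$.
\end{abstract}

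\maketitle

\section{Introduction}

A Dirichlet series with a functional equation has an analytic conductor $C$. The subconvexity problem asks for a bound $C^{1/4-\delta}$ at the centre of symmetry, and the Lindel\"of hypothesis predicts $C^{\eps}$. For multiple Dirichlet series, subconvex bounds have been obtained in a few two-variable examples. The first is due to Blomer \cite{Bl1}, for a series built from quadratic characters; see also \cite{Da, PRR}. Blomer, Goldmakher and Louvel \cite{BGL} treated an analogue with characters of order $n$ and reached the exponent $1/4-1/(12n+12)$. These arguments use an approximate functional equation and a large sieve, and they depend on the shape of the series at hand.\\

The basic family in the subject consists of the Weyl group multiple Dirichlet series \cite{BBCFH}, which exist for every root system and every $n$. Fix $n\geq 3$ and a number field $K$ of degree $d$ containing the group $\mu_n$ of $n$-th roots of unity, and fix an embedding $\mu_n\subset\C^\times$. Let $G$ be a split, simply connected, almost simple group over $K$ with Borel subgroup $B=TU$, root system $\Phi$, simple roots $\alpha_1,\dots,\alpha_r$ and long Weyl element $w_0$. Let $\wt G$ be the $n$-fold metaplectic cover of $G(\A)$, and let $\wt T$ be the preimage of $T(\A)$. We fix a non-degenerate character $\psi$ of $U(K)\backslash U(\A)$. We also fix a finite set $S$ of places, containing those above $2n\infty$, such that $\psi$ is unramified outside $S$ and the ring $\oh_S$ is principal.

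Let $\vartheta$ be a genuine function on $T(K)\backslash\wt T$ that is right invariant under an open subgroup containing $T(K_\infty)$ and all $T(\oh_v)$, $v\notin S$. For $u\in U(\A^S)$ let $t(u)$ be the $\wt T$-component in the Iwasawa decomposition of $w_0u$ over $\A^S$. Up to units it lies over $\prod_i\alpha_i^\vee(\fc_i(u))$ for certain integral ideals $\fc_i(u)$. We put
\[
H(\fc_1,\dots,\fc_r)=\n(\fc_1\cdots\fc_r)^{-1/2}\int_{\{u\,:\,\fc_i(u)=\fc_i\text{ for all }i\}}\vartheta(t(u))\,\overline{\psi(u)}\,du,
\]
where $\n$ is the norm. For $\Re s_i$ large we define
\begin{equation}\label{defZ}
Z(s_1,\dots,s_r)=\sum_{\fc_1,\dots,\fc_r}\frac{H(\fc_1,\dots,\fc_r)}{\n\fc_1^{s_1}\cdots\n\fc_r^{s_r}},
\end{equation}
the sum being over ideals coprime to $S$. This is the Whittaker coefficient of a Borel Eisenstein series on $\wt G$, and it continues meromorphically to $\C^r$. We take \eqref{defZ} as the definition of a Weyl group multiple Dirichlet series. There are also combinatorial constructions \cite{BBF, CG}. They are compared with \eqref{defZ} in \cite{BBF} for type $A$, and in \cite{Ch} more generally under a condition on the dual root datum. Our proofs do not use these comparisons.

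Let $Q$ be the Weyl invariant quadratic form that equals $1$ on short coroots, and put $n_\alpha=n/\gcd(n,Q(\alpha^\vee))$. For $z\in\C^r$ and $\alpha^\vee=\sum k_i\alpha_i^\vee$ write $z_\alpha=\sum k_iz_i$. In the variables $s_i=1/2+z_i$, the functional equations of $Z$ involve the gamma factors $\Gamma(z_\alpha+j/n_\alpha)^{d/2}$ with $\alpha>0$ and $0<j<n_\alpha$, cf.\ \cite{CG}. The analytic conductor at the point $s_i=1/2+it_i$ is therefore
\[
C=\prod_{\alpha>0}(1+|t_\alpha|)^{d(n_\alpha-1)}.
\]
In higher rank even the ``convexity'' bound $C^{1/4+\eps}$ is not automatic. Interpolating across the functional equation attached to $w_0$ multiplies the exponent of each factor by the height of $\alpha^\vee$; see \cite[Appendix I]{BGL} for this phenomenon in two variables. Our main result is the following.

\begin{thm}\label{thm1}
There is a constant $\kappa>0$ depending only on $\Phi$ such that
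\[
Z(1/2+it_1,\dots,1/2+it_r)\ll\prod_{\alpha>0}(1+|t_\alpha|)^{d(\frac12-\frac{\kappa}{n})+\eps}
\]
for all $t\in\R^r$ and $\eps>0$. In particular, if $m=\min_\alpha n_\alpha\geq 3$, then for some $\delta>0$ we have
\[
Z(1/2+it_1,\dots,1/2+it_r)\ll C^{\frac{1}{2(m-1)}-\delta}.
\]
\end{thm}

In simply laced type we have $m=n$. The condition $m\geq3$ fails only for $n=4$ in types $B$, $C$, $F$ and for $n=3,6$ in type $G_2$. In every other case the bound is subconvex, in any rank and in all ranges where the conductor drops. For $m\geq4$ the exponent is below the Weyl exponent $1/6$, and it tends to $0$ as $n\to\infty$.

The same holds with character twists. Fix an ideal $\ff$ supported on $S$, and let $\fq$ be any ideal coprime to $S$. Let $\chi=(\chi_1,\dots,\chi_r)$ be a tuple of unitary Hecke characters modulo $\ff\fq$, and let $Z(s,\chi)$ be the series \eqref{defZ} twisted by $\prod\chi_i(\fc_i)$ and restricted to ideals coprime to $\fq$. Put $\chi_\alpha=\prod\chi_i^{k_i}$. If a Hecke character $\omega$ is given at the complex place $v$ by $x\mapsto(x/|x|)^k|x|^{i\tau}$, we write $\nu_v(\omega)=(k,\tau)$, and we set $C_\infty(\omega)=\prod_{v\mid\infty}(1+\|\nu_v(\omega)\|)^2$.

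\begin{thm}\label{thm2}
Let $V=\prod_{\alpha>0}\big(\n\fq\cdot C_\infty(\chi_\alpha)\big)$. Then
\[
Z(1/2,\dots,1/2,\chi)\ll V^{\frac12-\frac\kappa n+\eps}.
\]
For $G=SL_2$ one can take $\kappa=1/8$.
\end{thm}

Implied constants may depend on $n$, $K$, $G$, $S$, $\psi$, $\vartheta$, $\ff$ and $\eps$. They are ineffective, because we use Siegel's theorem.\\

The case of rank one already has arithmetic content. Let $\psi_S$ be the $S$-part of a non-trivial character of $K\backslash\A$ that is unramified outside $S$. For $0\neq c\in\oh_S$ let
\[
g(c)=\n c^{-1/2}\sum_{x\bmod c}\Big(\frac xc\Big)\psi_S\Big(\frac xc\Big)
\]
be the normalized Gau{\ss} sum of the $n$-th power residue symbol, where $\n c=\#\oh_S/c$. We call a function $\Psi$ on $K_S^\times=\prod_{v\in S}K_v^\times$ \emph{admissible} if it factors through a finite quotient and satisfies $\Psi(\epsilon c)(\epsilon/c)=\Psi(c)$ for all $\epsilon\in\oh_S^\times$ and $0\neq c\in\oh_S$. Then $\Psi(c)g(c)$ depends only on the ideal $(c)$, and we can form Kubota's Dirichlet series
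\[
D(s,\chi,\Psi)=\sum_{(c),\ (c,\fq)=1}\frac{\Psi(c)g(c)\chi(c)}{\n c^{s}}.
\]

\begin{cor}\label{cor1}
For admissible $\Psi$ and any unitary Hecke character $\chi$ modulo $\ff\fq$ we have
\[
D(1/2,\chi,\Psi)\ll_\Psi\big(\n\fq\cdot C_\infty(\chi)\big)^{\frac12-\frac1{8n}+\eps}.
\]
\end{cor}

\noindent For generic $\chi$ the convexity exponent is $(n-1)/4$. So a series whose functional equation has degree $n-1$ obeys a bound that would be subconvex in degree $2$.

\begin{cor}\label{cor2}
Let $n=5$ or $n\geq7$. Let $\Psi$ be admissible, let $\chi$ be a unitary Hecke character unramified outside $S$, and let $F\in C_c^\infty(0,\infty)$. Then
\[
\sum_{(c)}\Lambda(c)\Psi(c)g(c)\chi(c)F\Big(\frac{\n c}{X}\Big)\ll_{\Psi,\chi,F}X^{\frac56-\frac1{500n}}.
\]
\end{cor}

\noindent Patterson \cite{Pa} obtained a power saving for every $n$, with exponents no smaller than $19/20$. The bound $X^{5/6+\eps}$ was proved by Heath-Brown \cite{HB} for $n=3$, and by David, Dunn, Hamieh and Lin \cite{DDHL} for $n=4$. The latter authors point to the large conductor of Kubota's series as the obstacle to reaching $5/6$ when $n\geq5$, and Corollary \ref{cor1} removes this obstacle. For $n=3$ the exponent $5/6$ is the true size of Kummer's bias, see \cite{DR} under GRH and \cite{OA1} unconditionally. By \eqref{parity} below, $n=6$ is then also a real exception for suitable $\chi$. Corollary \ref{cor2} shows that no other order $n\geq5$ has a bias of this size.\\

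The proof of Theorem \ref{thm2} uses no approximate functional equation. We write $Z$ as the inner product of an Eisenstein series and a Poincar\'e series. The Eisenstein series has mean square $V^\eps$ on compact sets. The Poincar\'e series can be supported on a set of volume $1/V$, and this volume does not depend on $n$. The Cauchy--Schwarz inequality then gives $V^{1/2+\eps}$, and an amplifier saves a further power.

Several ingredients have precedents. Sarnak \cite{Sa} and Gelbart and Lapid \cite{GL} compared Whittaker coefficients with norms of Eisenstein series on linear groups, in order to bound $L$-functions from below. Our archimedean test vectors are in the spirit of Jana and Nelson \cite{JN}. The vanishing of Kloosterman terms at large level is familiar from \cite{Bl2}, and amplification from \cite{IS}. The identity \eqref{parity} appears for $n=4$ in \cite{DDHL}, and its sextic case is a key step in \cite{OA2}. Corollary \ref{cor2} also uses de Faveri's sharpening \cite{dF} of the large sieve of \cite{BGL}.

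Our results have limits. The method gives no subconvex bound for double covers. It gives none either for Kubota's series twisted by $\overline{(a/\cdot)}$ with $a$ squarefree, where the conductor drops to $\n a$. Corollary \ref{cor2} remains far from the conjectured exponent $1/2+1/n$. We have not optimized the numerical constants.

\section{Metaplectic Eisenstein series}\label{sec2}

We collect the facts that we need. The cover $\wt G$ was constructed by Matsumoto \cite{Mat}. It splits canonically over $G(K)$, over unipotent subgroups, over $G(K_\infty)$, and over $G(\oh_v)$ for $v\notin S$. We regard these groups as subgroups of $\wt G$. With $u_\alpha$ the root subgroups, put $w_\alpha(x)=u_\alpha(x)u_{-\alpha}(-1/x)u_\alpha(x)$ and $h_\alpha(x)=w_\alpha(x)w_\alpha(-1)$. At each place we have
\begin{equation}\label{steinberg}
\begin{split}
h_\alpha(x)h_\alpha(y)&=(x,y)_v^{Q(\alpha^\vee)}h_\alpha(xy),\\
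w_\alpha(-1)u_\alpha(x)&=u_\alpha(-1/x)\,h_\alpha(1/x)\,u_{-\alpha}(1/x),
\end{split}
\end{equation}
where $(\cdot,\cdot)_v$ is the $n$-th Hilbert symbol. We represent elements of the Weyl group $W$ by products of the $w_\alpha(-1)$. Absolute values $|\cdot|_v$ are normalized, so that $|x|_v=|x|^2$ at a complex place.

Let $\K=\prod\K_v$ be the standard maximal compact subgroup of $G(\A)$, with preimage $\wt\K$. Let $\omega_1,\dots,\omega_r$ be the fundamental weights, and put $\rho=\sum\omega_i$ and $\fa=X_*(T)\otimes\R$. Define $\ell:\wt G\to\fa$ by $e^{\la\omega,\ell(utk)\ra}=|\omega(t)|$. Let $A\subset T(K_\infty)$ be the usual subgroup that $\ell$ maps isomorphically onto $\fa$.

Let $\cH$ be the space of smooth genuine functions on $AT(K)U(\A)\backslash\wt G$, with the $L^2$-norm of $(AT(K)\backslash\wt T)\times\wt\K$. Let $\tau$ be an irreducible genuine automorphic representation of $\wt T$ that is trivial on $A$. We denote by $\cH(\tau)$ the space of $f\in\cH$ for which $t\mapsto f(tk)$ lies in $\tau$ for all $k\in\wt\K$. For $\lambda\in\fa_\C^*$ put
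\[
f_\lambda=f\,e^{\la\lambda+\rho,\ell\ra},\qquad E(f,\lambda)(g)=\sum_{\gamma\in B(K)\backslash G(K)}f_\lambda(\gamma g).
\]
Let $M(w,\lambda):\cH(\tau)\to\cH(w\tau)$ be the standard intertwining operators. The next proposition is contained in \cite[II.1.8, II.2.1, IV.1.8--11]{MW}, where covering groups are allowed.

\begin{prop}\label{MW}
Let $f\in\cH(\tau)$ be $\wt\K$-finite.

\emph{(a)} The functions $E(f,\lambda)$ and $M(w,\lambda)f$ are meromorphic in $\lambda$ and holomorphic on $i\fa^*$, where $M(w,\lambda)$ is unitary. They satisfy
\[
E(f,\lambda)=E(M(w,\lambda)f,w\lambda),\qquad M(ww',\lambda)=M(w,w'\lambda)M(w',\lambda).
\]

\emph{(b)} For $\eta\in C_c^\infty(\fa)$ let $\widehat\eta(\lambda)=\int\eta(X)e^{-\la\lambda,X\ra}dX$ and $\theta(g)=\sum_\gamma f_0(\gamma g)\eta(\ell(\gamma g))$. With a suitable normalization of $d\lambda$, and for $\sigma$ large, we have
\[
\|\theta\|^2=\int_{\Re\lambda=\sigma\rho}\ \sum_{w\in W}\widehat\eta(\lambda)\,\overline{\widehat\eta(-w\bar\lambda)}\,\la M(w,\lambda)f,f\ra\,d\lambda .
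\]
\end{prop}

We have $\tau\cong\otimes\tau_v$ with $\tau_v$ finite-dimensional. Correspondingly $f_\lambda$ lies in a tensor product of normalized induced representations $I(\tau_ve^\lambda)$, whose elements are functions with values in $\tau_v$. By \eqref{steinberg}, the map $x\mapsto h_\alpha(x^{n_\alpha})$ is a homomorphism into the centre of $\wt T$. Composing it with the central character of $\tau$ gives a unitary Hecke character $\omega_{\tau,\alpha}$. For the following local facts see \cite{Mc, GG, Ga}.

\begin{lem}\label{local}
Let $v\notin S$ have uniformizer $\varpi$, and suppose that $\tau_v$ has a non-zero $T(\oh_v)$-fixed vector.

\emph{(a)} The $\K_v$-fixed vectors in $I(\tau_ve^\lambda)$ form a line.

\emph{(b)} Let $\alpha$ be simple and $z=\la\lambda,\alpha^\vee\ra$. On normalized spherical vectors, the local intertwining operator for $s_\alpha$ is multiplication by $L_v(n_\alpha z,\omega_{\tau,\alpha})/L_v(n_\alpha z+1,\omega_{\tau,\alpha})$.

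\emph{(c)} If $\mu\in nX_*(T)$ and $\wt\varpi^\mu$ is a lift of $\varpi^\mu$, then $\K_v\wt\varpi^\mu\K_v$ maps bijectively onto $\K_v\varpi^\mu\K_v$.
\end{lem}

We now relate $Z$ to these objects. The functions $\vartheta$ of a given level form a finite-dimensional space. By linearity we may assume that $\vartheta=\otimes\vartheta_v$ is a pure tensor in an irreducible automorphic representation $\tau^0$ of $\wt T$. We view $\chi$ as the character $\prod\alpha_i^\vee(x_i)\mapsto\prod\chi_i(x_i)$ of $T(\A)$, and we write
\begin{equation}\label{tau}
\tau^0\otimes\chi=\tau e^{\lambda_0},\qquad\tau\text{ trivial on }A,\quad\lambda_0\in i\fa^*.
\end{equation}
Let $S'$ consist of $S$ and the primes dividing $\fq$. For $v\in S'$ let
\[
J_v(f_v)=\int_{U(K_v)}f_v(w_0u)\overline{\psi(u)}\,du\ \in\ \tau_v
\]
be the Jacquet integral. It is entire in $\lambda$. At a complex place it is a non-zero continuous functional on smooth vectors \cite[Chapter 15]{Wa}.

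Suppose that $f=\otimes f_v$ is $\wt\K$-finite, and that $f_v$ is spherical with $f_v(1)=\vartheta_v$ for $v\notin S'$. Let $g$ be supported at $S'$, and suppose that $J_v(g_vf_{v,\lambda})=j_v\vartheta_v$ with scalars $j_v$ for all $v\in S'$. Since $\psi$ is non-degenerate, only the big Bruhat cell contributes to the Whittaker coefficient. With a suitable normalization of measures we obtain, for $\lambda=\lambda_0+\sum z_i\omega_i$,
\begin{equation}\label{unfold}
\int_{U(K)\backslash U(\A)}E(f,\lambda)(ug)\overline{\psi(u)}\,du=Z(1/2+z,\chi)\prod_{v\in S'}j_v .
\end{equation}
The $j_v$ can be made non-zero at any given $\lambda$ (for finite $v$ see Lemma \ref{test}). Hence $Z$ is meromorphic, and it is holomorphic on $\Re z=0$.

\section{A mean square bound for Eisenstein series}\label{sec3}

Let $Y\geq 2$. We say that $f\in\cH(\tau)$ has \emph{size at most $Y$} if the following conditions hold.
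\begin{itemize}
\item The differential of $\tau_\infty$ and the highest weights of the $\K_\infty$-types of $f$ have norm at most $Y$.
\item The vector $f$ is fixed by a principal congruence subgroup $\K(\fn)$ with $\n\fn\leq Y$.
\end{itemize}
Here norms are $W$-invariant. The ideal $\fn$ is always divisible by a fixed ideal supported on $S$, chosen so that $\K(\fn)$ is a normal subgroup of $\wt\K$. Intertwining operators preserve these conditions.

\subsection{Intertwining operators}

Let $\alpha$ be a simple root. The operator $M(s_\alpha,\lambda)$ depends only on $z=\la\lambda,\alpha^\vee\ra$. We write $M(z)$ for its restriction to the finite-dimensional space of vectors in $\cH(\tau)$ of size at most $Y$ and given level $\fn$.

\begin{lem}\label{intertwine}
\emph{(a)} For each $\eps>0$ there is $c>0$ such that $M(z)$ is holomorphic and $\|M(z)\|\leq2$ in the region $|\Re z|\leq cY^{-\eps}$, $|\Im z|\leq Y$.

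\emph{(b)} In $\Re z\geq0$ the only possible singularity of $M(z)$ is a simple pole at the point, if there is one, where $\omega_{\tau,\alpha}|\cdot|^{n_\alpha z}=|\cdot|$. Moreover $M(z)$ has polynomial growth in vertical strips contained in $\Re z\geq 0$.
\end{lem}

\begin{proof}
Write $\omega=\omega_{\tau,\alpha}$, and let $\Sigma$ consist of $S$ and the primes dividing $\fn$. By Lemma \ref{local},
\begin{equation}\label{factor}
M(z)=\frac{L^\Sigma(n_\alpha z,\omega)}{L^\Sigma(n_\alpha z+1,\omega)}\bigotimes_{v\in\Sigma}M_v(z).
\end{equation}
By \eqref{steinberg}, for $k\in\wt\K_v$ the value $M_v(z)f(k)$ equals
\[
\int_{|x|_v\leq1}f_\lambda(w_\alpha(-1)u_\alpha(x)k)\,dx+\int_{|y|_v<1}|y|_v^{z-1}\tau_v(h_\alpha(y))f_\lambda(u_{-\alpha}(y)k)\,dy.
\]
The first integral is entire.

Let $v$ be finite with residue field of order $q$. For $|y|_v\leq|\fn|_v$ we have $f_\lambda(u_{-\alpha}(y)k)=f(k)$, and $\tau_v(h_\alpha(\varpi^{n_\alpha}y))=\omega_v(\varpi)\tau_v(h_\alpha(y))$. So this part of the second integral is a geometric series. Put $D_v(z)=1-\omega_v(\varpi)q^{-n_\alpha z}$. Then $D_vM_v$ is entire, and by Minkowski's inequality its norm is $\ll(q/|\fn|_v)^{O(1)}$ in fixed vertical strips.

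Let $v$ be complex. Replacing $f_\lambda(u_{-\alpha}(y)k)$ by $f(k)$ causes an error of $L^2$-norm $\ll|y|_v^{1/2}(Y+|z|)^{O(1)}\|f\|$. The remaining integral either vanishes or is a constant multiple of $1/(z-z_v)$, where $z_v\in i\R$ and $z_v\ll Y$. Put $D_v(z)=1$ or $D_v(z)=z-z_v$ accordingly. Then $D_vM_v$ is holomorphic of norm $\ll(Y+|z|)^{O(1)}$ in fixed vertical strips contained in $\Re z\geq-1/4$.

The character $\omega$ has analytic conductor $Y^{O(1)}$. By the classical zero-free region \cite[Chapter 5]{IK} and Siegel's theorem, the quotient of $L$-functions in \eqref{factor} is holomorphic and $\ll Y^{O(1)}$ for $|\Re z|\leq\beta$ and $|\Im z|\leq Y+2$, where $\beta\asymp Y^{-\eps/2}$. The zeros of $D=\prod_{v\in\Sigma}D_v$ lie on the imaginary axis, where $M$ is holomorphic by Proposition \ref{MW}. Hence $M$ is holomorphic in this rectangle.

The function $D$ has $O(\log Y)$ factors, and $O(\log Y)$ zeros in each unit interval. So we can move the horizontal sides of the rectangle inwards by at most $1$, in such a way that they have distance $\gg1/\log Y$ from all zeros. On the new boundary we have $|D|\geq\exp(-O(\log^2Y))$. By the maximum principle, $\log\|M(z)\|\ll\log^2Y$ inside.

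On the imaginary axis $\log\|M(z)\|=0$. We apply the two constants theorem to this subharmonic function on half discs of radius $\beta$ centred on the axis. This gives
\[
\log\|M(z)\|\ll\beta^{-1}|\Re z|\log^2Y\qquad(|\Re z|\leq\beta/2,\ |\Im z|\leq Y),
\]
and (a) follows.

In $\Re z>0$ the local operators are holomorphic, so the statement about poles follows from \eqref{factor}. Polynomial growth follows from \eqref{factor} when $\Re z\geq c(Y+|z|)^{-\eps}$. Otherwise it follows from (a), with $Y+|z|$ in place of $Y$.
\end{proof}

\subsection{The mean square}

Let $\Omega_Y$ be the set of $g\in G(K)\backslash G(\A)$ such that $\la\omega_i,\ell(\gamma g)\ra\leq\log Y$ for all $i$ and all $\gamma\in G(K)$. We write $\|\cdot\|_Y$ for the $L^2$-norm on $\Omega_Y$.

Each $M(w,\lambda)$ is a product of operators of rank one, evaluated at $\la\lambda,\alpha^\vee\ra$ for various positive roots $\alpha$. By Lemma \ref{intertwine}, in the closed positive chamber each factor has at most one polar hyperplane $\la\lambda,\alpha^\vee\ra=z'$, and $\Re z'=1/n_\alpha$. For $\lambda_0\in i\fa^*$ we put
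\begin{equation}\label{defp}
p(\mu)=\prod_{(\alpha,z')}\Big(1-\frac{\la\mu,\alpha^\vee\ra}{z'-\la\lambda_0,\alpha^\vee\ra}\Big),
\end{equation}
where the product runs over the poles of all factors of all $M(w,\lambda)$, $w\in W$. This polynomial has bounded degree and bounded coefficients, and $p(0)=1$.

\begin{prop}\label{meansquare}
Let $f\in\cH(\tau)$ have size at most $Y$, and let $\lambda_0\in i\fa^*$ with $\|\lambda_0\|\leq Y$. Then for $0\leq\sigma\leq2$ we have
\[
\|p(\sigma\rho)E(f,\lambda_0+\sigma\rho)\|_Y\ll Y^{r\sigma+\eps}\|f\|.
\]
In particular $\|E(f,\lambda_0)\|_Y\ll Y^\eps\|f\|$.
\end{prop}

\begin{proof}
Fix a non-negative $\eta_0\in C_c^\infty(\fa)$ with integral $1$, and define $\eta\in C_c^\infty(\fa)$ by $\widehat\eta=p\,\widehat\eta_0$. For $X\in\fa$ let
\[
\theta_X(g)=\sum_{\gamma\in B(K)\backslash G(K)}f_{\lambda_0}(\gamma g)\,\eta(\ell(\gamma g)-X).
\]
We apply Proposition \ref{MW}(b). The transform that occurs there is $\widehat\eta(\lambda-\lambda_0)e^{-\la\lambda-\lambda_0,X\ra}$. It cancels the poles of all $M(w,\lambda)$ in the positive chamber, so Lemma \ref{intertwine}(b) allows us to move the contour to $\Re\lambda=0$. There the operators are unitary, and the Cauchy--Schwarz inequality gives
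\[
\|\theta_X\|^2\ll\|f\|^2\int_{i\fa^*}|\widehat\eta(\mu)|^2\,|d\mu|\ll\|f\|^2
\]
uniformly in $X$.

For $\Re z$ large we have
\[
\widehat\eta(z\rho)E(f,\lambda_0+z\rho)=\int_\fa\theta_X\,e^{z\la\rho,X\ra}dX.
\]
On $\Omega_Y$ the function $\theta_X$ vanishes unless $\la\omega_i,X\ra\leq\log Y+O(1)$ for all $i$. Since $\rho=\sum\omega_i$, the integral converges in $L^2(\Omega_Y)$ whenever $\Re z>0$. So the left hand side is holomorphic in that half plane, and
\begin{equation}\label{right}
\|\widehat\eta(z\rho)E(f,\lambda_0+z\rho)\|_Y\ll(\Re z)^{-r}Y^{r\Re z}\|f\|\qquad(0<\Re z\leq2).
\end{equation}

Let $\beta=cY^{-\eps}$ with $c$ small. As $\widehat\eta_0(\sigma\rho)\asymp1$, the estimate \eqref{right} proves the proposition for $\sigma\geq\beta/2$, after renaming $\eps$. On the disc $|z|\leq\beta$ we have $\widehat\eta(z\rho)\asymp1$. On the left half of this disc we use
\[
E(f,\lambda_0+z\rho)=E\big(M(w_0,\lambda_0+z\rho)f,\,w_0\lambda_0-z\rho\big).
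\]
By Lemma \ref{intertwine}(a) the vector on the right is holomorphic in $z$ and has norm $\ll\|f\|$, and \eqref{right} applies to it. Together with Proposition \ref{MW}(a) this shows that $E(f,\lambda_0+z\rho)$ is holomorphic on the disc, with
\[
\|E(f,\lambda_0+z\rho)\|_Y\ll|\Re z|^{-r}\|f\|.
\]
On the circle $|z|=\beta$ we have $|z^2+\beta^2|=2\beta|\Re z|$. We apply the maximum principle to $(z^2+\beta^2)^rE(f,\lambda_0+z\rho)$ and get $\|E(f,\lambda_0+z\rho)\|_Y\ll\beta^{-r}\|f\|$ for $|z|\leq\beta/2$. This covers the remaining values of $\sigma$.
\end{proof}

\section{The Whittaker coefficient}\label{sec4}

In this section we prove Theorems \ref{thm1} and \ref{thm2}. We keep the notation \eqref{tau} and put $\pi_v=I(\tau^0_v\otimes\chi_v)$. Let $N$ be the number of positive roots. We factor $V=\prod_{v\in S'}V_v$, where
\[
V_v=\prod_{\alpha>0}(1+\|\nu_v(\chi_\alpha)\|)^2\quad(v\mid\infty),\qquad V_v=|\fq|_v^{-N}\quad(v\nmid\infty).
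\]
Since $O(1)^{\#S'}\ll V^\eps$, we may lose a constant factor at each place in $S'$.

In the $i$-th fundamental representation of $G$ we fix an integral basis of weight vectors, and we let $e_i$ be its highest weight vector. The coordinates with respect to the other basis vectors will be called \emph{lower coordinates}.

By a \emph{test function} we mean a bounded measurable genuine function $\phi$, local or global, that satisfies $\phi(ug)=\psi(u)\phi(g)$ and has compact support modulo $U$. Norms and inner products of test functions are taken on $U\backslash G$.

\subsection{Test vectors}

\begin{lem}\label{test}
For each $v\in S'$ there are a smooth vector $f_v\in\pi_v$, a set $\cB_v\subset G(K_v)$, a test function $\phi_v$ supported above $U(K_v)\cB_v$, and numbers $R_{v,1},\dots,R_{v,r}\geq1$ with the following properties.

\emph{(a)} We have $\|f_v\|\ll1$, $\|\phi_v\|^2\ll V_v$, and
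\[
\int_{U(K_v)\backslash G(K_v)}J_v(gf_v)\overline{\phi_v(g)}\,dg=c_v\vartheta_v,\qquad|c_v|\asymp1.
\]

\emph{(b)} For $b,b'\in\cB_v$, each lower coordinate $x$ of $b'b^{-1}e_i$ satisfies $|x|_v\ll1/R_{v,i}$. Moreover $V_v\ll\prod_iR_{v,i}^N$.

\emph{(c)} If $v$ is finite, then $\cB_v\subset\K_v$, and $f_v$ has level dividing $\fq$ times a fixed ideal. If $v$ is complex, then $\cB_v$ lies in a fixed compact set, and $\|\Delta^kf_v\|\ll_kV_v^k$ for all $k$, where $\Delta$ is the Casimir operator of $\K_v$.
\end{lem}

\begin{proof}
Put $\chi'(t)=\chi_v(w_0tw_0^{-1})$. First let $v\mid\fq$. Let $\cB_v$ be the preimage of $B(\oh_v/\fq)$ in $\K_v$, which has index $\asymp V_v$. Then $\chi'$ defines a character of $\cB_v$. Let $f_v$ be supported above $B(K_v)w_0\cB_v$, with $f_v(w_0k)=\chi'(k)\vartheta_v$ for $k\in\cB_v$. This is well defined, because $T(\oh_v)$ acts on $\vartheta_v$ through $\chi_v$.

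By the Iwahori factorization, $w_0u$ lies in the support of $f_v$ exactly when $u\in U(\oh_v)$. So $J_v(kf_v)=\chi'(k)\vartheta_v$ for $k\in\cB_v$. We let $\phi_v(uk)$ be $\psi(u)\chi'(k)$ divided by the volume of $U\backslash U\cB_v$, and we take $R_{v,i}=|\fq|_v^{-1}$. All claims follow.

If $v\in S$ is finite, we use the same construction with a fixed, sufficiently small principal congruence subgroup $\cB_v$ and its trivial character. We take $R_{v,i}=1$.\\

Now let $v$ be complex, so that the cover splits and $\tau^0_v$ is trivial. The intertwining operators $I(\chi_v)\to I(w\chi_v)$, normalized by the local coefficients, are unitary and preserve the Jacquet functional \cite[\S3.1]{Sh}. (Other choices of measures and representatives change this by a factor of absolute value $\asymp1$.) Hence we may replace $\chi_v$ by any Weyl translate.

There is a linear form $L$ on $\R^2$ such that $|L(\nu_v(\chi_\alpha))|\asymp\|\nu_v(\chi_\alpha)\|$ for all roots $\alpha$, because only $N$ directions have to be avoided. We choose the Weyl translate so that $L(\nu_v(\chi'_i))\geq0$ for all $i$, where $\chi_i'=\chi'\circ\alpha_i^\vee$. Put $R_{v,i}=(1+\|\nu_v(\chi'_i)\|)^2$. For $\alpha>0$ let $R_\alpha$ be the largest $R_{v,i}$ such that $\alpha_i$ occurs in $\alpha$. The number $L(\nu_v(\chi'_\alpha))$ is a positive linear combination of the corresponding $L(\nu_v(\chi'_i))$. Therefore $R_\alpha\asymp(1+\|\nu_v(\chi'_\alpha)\|)^2$, and
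\[
V_v\asymp\prod_{\alpha>0}R_\alpha\leq\prod_iR_{v,i}^N.
\]

Let $c>0$ be a small constant. Let $\cB_v$ be the set of products $\bar ut$, where $t\in T(\C)$ is within distance $c$ of the identity and
\[
\bar u=\prod_{\alpha>0}u_{-\alpha}(x_\alpha),\qquad|x_\alpha|\leq cR_\alpha^{-1/2}.
\]
Then $U\backslash U\cB_v$ has volume $\asymp1/V_v$. The factor $u_{-\alpha}(x_\alpha)$ fixes $e_i$ unless $\alpha_i$ occurs in $\alpha$, and in that case $R_\alpha\geq R_{v,i}$. Hence
\begin{equation}\label{close}
\bar u^{\pm1}e_i=e_i+O(cR_{v,i}^{-1/2}),
\end{equation}
which gives (b).

Fix a smooth function $F_0\geq0$ on $U(\C)$ with integral $1$, supported close to the identity. Let $f_v$ be the vector supported on the big cell with $f_v(w_0u)=F_0(u)$. Let $f^{\mathbf 1}$ be the vector defined in the same way for the trivial character. If $\Delta_i(g)$ denotes the coefficient of $e_i$ in $ge_i$, then
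\[
f_v(w_0g)=f^{\mathbf 1}(w_0g)\prod_i\chi_i'(\Delta_i(g)).
\]
This shows that $\|f_v\|\ll1$, and it gives (c).

Let $g=\bar ut\in\cB_v$. The function $u\mapsto f^{\mathbf 1}(w_0ug)$ is supported in a fixed compact set, where it equals $F_0(u)+O(c)$. On this set \eqref{close} gives $\Delta_i(ug)=\omega_i(t)(1+O(cR_{v,i}^{-1/2}))$. Since $\chi'_i(1+y)=1+O(R_{v,i}^{1/2}|y|)$, we get $\prod_i\chi_i'(\Delta_i(ug))=\chi'(t)(1+O(c))$. If first the support of $F_0$ and then $c$ are chosen small enough, it follows that
\begin{equation}\label{jacquet}
|J_v(gf_v)-\chi'(t)|\leq1/2.
\end{equation}
So (a) holds with $\phi_v(u\bar ut)=\psi(u)\chi'(t)/\vol(U\backslash U\cB_v)$.
\end{proof}

\subsection{The amplifier}

Let $\fp\notin S'$ be a prime of norm $q$. Let $\phi_\fp^0$ be the right $\K_\fp$-invariant test function supported above $U(K_\fp)\K_\fp$ with $\phi^0_\fp(1)=1$. It has norm $1$. Let $\mu=n\sum_{\alpha>0}\alpha^\vee$, and put $\mathcal D_\fp=\K_\fp\varpi^\mu\K_\fp$. This set is stable under inversion.

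\begin{lem}\label{amplifier}
There is a right $\K_\fp$-invariant test function $\phi_\fp^1$, supported above $U(K_\fp)(\K_\fp\cup\mathcal D_\fp\cup\mathcal D_\fp^2)$, such that
\[
\la\phi_\fp^1,\phi_\fp^0\ra=0,\qquad\|\phi_\fp^1\|\ll1,\qquad\la\mathcal W,\phi_\fp^1\ra=\mathcal W(1)
\]
for every $\psi$-Whittaker function $\mathcal W$ attached to the spherical vector of $\pi_\fp$.
\end{lem}

\begin{proof}
We drop the index $\fp$. Let
\[
\cT\phi(g)=q^{-\la\rho,\mu\ra}\sum_{x\in\K\wt\varpi^\mu\K/\K}\phi(gx).
\]
By Lemma \ref{local}(c) the terms correspond to the cosets in $\mathcal D/\K$. By Lemma \ref{local}(a) there is a number $a$, depending only on $\pi_\fp$, with $\cT\mathcal W=a\mathcal W$.

Let $\delta$ be the modular character of $B$, extended to a right $\K$-invariant function. Macdonald's formula \cite{Mac} gives
\[
q^{-\la\rho,\mu\ra}\sum_{x\in\mathcal D/\K}\delta^{1/2}(x)\ll1.
\]
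The normalized spherical vector has pointwise norm $\delta^{1/2}$, so $a\ll1$. Schur's test with the weight $\delta^{1/2}$ shows that $\|\cT\|\ll1$ on test functions.

Exactly one coset in $\mathcal D/\K$ lies in $U\varpi^{-\mu}\K$. Hence $|\cT\phi^0|=q^{-\la\rho,\mu\ra}$ on $U\varpi^\mu\K$. This set has volume $q^{2\la\rho,\mu\ra}$ modulo $U$, and $\phi^0$ vanishes on it. Therefore $\|(\cT-a)\phi^0\|\geq1$. We now put
\[
\phi^1=\phi^0-\frac{(\cT-a)^*(\cT-a)\phi^0}{\|(\cT-a)\phi^0\|^2}.
\]
The first two properties are clear, and the third follows from $(\cT-a)\mathcal W=0$.
\end{proof}

\subsection{The Poincar\'e series}

Put $R_i=\prod_{v\in S'}R_{v,i}$. By Lemma \ref{test}(b) we can fix an index $i$ with $R_i\gg V^{1/(rN)-\eps}$. Let $h=\max_j\sum_{\alpha>0}\la\omega_j,\alpha^\vee\ra$, and put
\begin{equation}\label{kappa}
\kappa=\frac1{8hrN},\qquad L=V^{2\kappa/n-\eps}.
\end{equation}
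For $SL_2$ this gives $\kappa=1/8$. We assume that $V$ is large. Let $\mathcal L$ be the set of primes outside $S'$ of norm at most $L$. Since $\#S'\ll\log V$, we have $\#\mathcal L\gg L/\log L$. Define
\[
\phi=\frac1{\#\mathcal L}\sum_{\fp\in\mathcal L}\ \bigotimes_{v\in S'}\phi_v\otimes\phi^1_\fp\otimes\bigotimes_{v\notin S'\cup\{\fp\}}\phi_v^0,\qquad P(g)=\sum_{\gamma\in U(K)\backslash G(K)}\phi(\gamma g).
\]
The summands of $\phi$ are pairwise orthogonal, so
\begin{equation}\label{normphi}
\|\phi\|^2\ll V^{1+\eps}/L.
\end{equation}
The function $\phi$ is supported above $U(\A)\cB$. Here $\cB$ consists of those $b$ with $b_v\in\cB_v$ for $v\in S'$ and $b_v\in\K_v$ for $v\notin S'$, except that one component $b_\fp$ with $\fp\in\mathcal L$ may lie in $\mathcal D_\fp\cup\mathcal D_\fp^2$. This component and its inverse have norm at most $L^{2nh}$ in each fundamental representation.

\begin{lem}\label{poincare}
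The function $P$ is supported above $\Omega_Y$ for some $Y=V^{O(1)}$, and $\|P\|\ll\|\phi\|$.
\end{lem}

\begin{proof}
For a $\K$-invariant adelic height we have $e^{\la\omega_j,\ell(g)\ra}=\|g^{-1}e_j\|^{-1}$, and non-zero rational vectors have height $\gg1$. Modulo $G(K)$, a point of the support of $P$ has the form $ub$, with $b\in\cB$ and $u$ in a fixed compact set. For $\gamma\in G(K)$ we get $\|(\gamma ub)^{-1}e_j\|\gg L^{-2nh}$. This proves the first claim.

For the second claim we unfold $\la P,P\ra$ and use the Bruhat decomposition. For $\gamma=tw$ with $t\in T(K)$ and $w\in W$, put $U_\gamma=U\cap\gamma^{-1}U\gamma$. Then
\[
\|P\|^2=\sum_{\gamma=tw}\ \int_{U(\A)\backslash G(\A)}\overline{\phi(g)}\int_{U_\gamma(K)\backslash U(\A)}\phi(\gamma ug)\overline{\psi(u)}\,du\,dg.
\]
Suppose that the term of $\gamma$ is non-zero. Then $\gamma=u'b'b^{-1}u''$ with $u',u''\in U(\A)$ and $b,b'\in\cB$. Moreover
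\begin{equation}\label{relevant}
\psi(\gamma u\gamma^{-1})=\psi(u)\qquad\text{for all }u\in U_\gamma(\A).
\end{equation}

The vector $\gamma e_i$ is $x$ times the basis vector of weight $w\omega_i$, for some $x\in K^\times$. Since $U$ raises weights, $x$ is also the corresponding coordinate of $u'^{-1}\gamma e_i=b'b^{-1}e_i$. If $w\omega_i\neq\omega_i$, this is a lower coordinate. The product formula and Lemma \ref{test}(b) then give
\[
1=\prod_v|x|_v\leq O(1)^{\#S'}L^{4nh}/R_i .
\]
By \eqref{kappa} this is impossible for large $V$. So $w\omega_i=\omega_i$, and the set $I$ of simple roots occurring in a reduced word for $w$ does not contain $\alpha_i$.

Suppose that $I$ is non-empty. As the Dynkin diagram is connected, some simple root $\alpha\notin I$ is adjacent to $I$. The difference $w\alpha-\alpha$ lies in the span of $I$, so $w\alpha>0$. By \eqref{relevant} the root $w\alpha$ is simple, and hence $w\alpha=\alpha$. Now $\la\alpha,\beta^\vee\ra\leq0$ for all $\beta\in I$. So the stabilizer of $\alpha$ in the Weyl group of $I$ is generated by the $s_\beta$, $\beta\in I$, with $\la\alpha,\beta^\vee\ra=0$. It follows that all of $I$ is orthogonal to $\alpha$, a contradiction.

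Thus $w=1$, and \eqref{relevant} forces $t$ into the finite centre of $G$. Each such term is at most $\|\phi\|^2$ in absolute value.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

The data $(\fq,\chi)$ with $V$ bounded form a compact set, on which $Z(1/2,\dots,1/2,\chi)$ is continuous. So we may assume that $V$ is large. Let $f\in\cH(\tau)$ correspond to the tensor product of the vectors of Lemma \ref{test} and the spherical vectors outside $S'$. Let $Y$ be a sufficiently large fixed power of $V$.

Decomposing $f$ according to its $\K_\infty$-types, we write $f=\sum_{j\geq0}f^{(j)}$, where $f^{(j)}$ has size at most $2^jY$. By Lemma \ref{test}(c) we have $\|f^{(j)}\|\ll_k2^{-jk}V^\eps$ for every $k$.

We unfold $\la E(f^{(j)},\lambda_0),P\ra$ to the integral of the Whittaker function against $\bar\phi$. By Lemma \ref{amplifier}, integration over the places outside $S'$ amounts to evaluation at the identity. We then apply \eqref{unfold} and sum over $j$, using the continuity of the archimedean Jacquet functional. By Lemma \ref{test}(a),
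\[
\sum_{j\geq0}\la E(f^{(j)},\lambda_0),P\ra=Z(1/2,\dots,1/2,\chi)\prod_{v\in S'}c_v .
\]
Proposition \ref{meansquare}, Lemma \ref{poincare} and \eqref{normphi} now give
\[
Z(1/2,\dots,1/2,\chi)\ll V^\eps\|P\|\sum_{j\geq0}(2^jY)^\eps\|f^{(j)}\|\ll V^{\frac12+O(\eps)}L^{-\frac12}.
\]
By \eqref{kappa} this proves Theorem \ref{thm2}. Theorem \ref{thm1} is the case $\fq=(1)$, $\chi_i=|\cdot|^{it_i}$, in which $V\asymp\prod_{\alpha>0}(1+|t_\alpha|)^d$. If $m\geq3$, this is at most $C^{1/(m-1)}$. \qed\\

For the next section we record a by-product in rank one.

\begin{lem}\label{strip}
Let $G=SL_2$. In the half plane $\Re s\geq1/2$ the function $Z(s,\chi)$ is holomorphic, apart from at most one simple pole, and it has polynomial growth in vertical strips. The position of the possible pole depends only on $\chi_\infty$, and its real part is $1/2+1/n$.
\end{lem}

\begin{proof}
Let $s=1/2+\sigma+it$ with $0\leq\sigma\leq2$. We repeat the argument above for the character $\chi|\cdot|^{it}$, with $E(f,\lambda_0+\sigma\rho)$ in place of $E(f,\lambda_0)$, and with $\phi_v^0$ at all places outside $S'$. Then $P$ is supported in a fixed compact set and is trivially $\ll V^{O(1)}$. In rank one no Weyl translate is needed in Lemma \ref{test}, and \eqref{jacquet} holds uniformly in $\sigma$. Proposition \ref{meansquare} therefore gives $p(\sigma\rho)Z(s,\chi)\ll_\chi(1+|t|)^{O(1)}$.

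By \eqref{defp} and Lemma \ref{intertwine}(b), the factor $p(\sigma\rho)$ is either $1$ or $(s_0-s)/(s_0-1/2-it)$. In the second case $\chi_\infty^n|\cdot|_\infty^{n(s_0-1/2)}=|\cdot|_\infty$. The lemma follows.
\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
In the appendix we check that $D(s,\chi,\Psi)$ is the series $Z(s,\chi)$ for $G=SL_2$ and a suitable $\vartheta$. So the corollary is a case of Theorem \ref{thm2}.
\end{proof}

For Corollary \ref{cor2} we need to absorb the M\"obius function into a Gau{\ss} sum. The product of the $n$-th power residue symbol and the quadratic symbol is a residue symbol of order $n'$, taken with respect to some embedding of $\mu_{n'}\subset K$ into $\C^\times$. Here $n'$ is $2n$, $n/2$ or $n$, according as $n$ is odd, $2$ modulo $4$, or divisible by $4$. Let $g'$ be its normalized Gau{\ss} sum.

\begin{lem}\label{moebius}
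There is a unitary Hecke character $\xi$, unramified outside $S$, with the following property. For every $\Psi$ admissible for $g$ there is a function $\Psi'$, admissible for $g'$, such that
\begin{equation}\label{parity}
\mu(c)\Psi(c)g(c)=\xi(c)\Psi'(c)g'(c)\qquad(0\neq c\in\oh_S).
\end{equation}
\end{lem}

\begin{proof}
The Chinese remainder theorem gives
\begin{equation}\label{twisted}
g(ab)=\Big(\frac ab\Big)\Big(\frac ba\Big)g(a)g(b),
\end{equation}
and $|g(c)|=\mu^2(c)$. The same holds for $g'$ and for the quadratic Gau{\ss} sum $g_2$.

For a prime $\pi$ we have $g(\pi)g_2(\pi)=\n\pi^{-1/2}J(\pi)g'(\pi)$, where $J(\pi)$ is the Jacobi sum of the two symbols. By Weil's theorem \cite{We1} and the Hasse--Davenport relation, $\xi(\pi)=-\n\pi^{-1/2}J(\pi)$ defines a unitary Hecke character that is unramified outside $2n$. Hence $\mu gg_2=\xi g'$ at primes. Both sides obey the same twisted multiplicativity, so they agree everywhere.

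For squarefree $c$ the sum $g_2(c)$ is a product of Weil indices at the primes dividing $c$. By the product formula \cite{We2} it is a function of the class of $c$ in $K_S^\times/K_S^{\times2}$. We take for $\Psi'$ the quotient of $\Psi$ by this function.
\end{proof}

We also use the large sieve of de Faveri \cite[Theorem 1.1]{dF}. Let $k\geq3$ with $\mu_k\subset K$. Let $a$ and $b$ run through suitably chosen generators of the squarefree ideals of $\oh_S$. Then for all complex numbers $y_b$,
\begin{equation}\label{sieve}
\sum_{\n a\leq A}\Big|\sum_{\n b\leq B}y_b\Big(\frac ab\Big)_k\Big|^2\ll(AB)^\eps\big(A+B+A^{1-\frac1k}B^{\frac2k}+A^{\frac2k}B^{1-\frac1k}\big)\sum_b|y_b|^2 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $\mathcal S_F(X)$ be the sum in question. Let $s_0$ be the possible pole of Lemma \ref{strip} for the order $n$ and the infinity type $\chi_\infty$. Let $s_0'$ be the possible pole for the order $n'$ and the infinity type $(\chi\xi)_\infty$. If no pole is possible, we take the point $0$ instead. Since $n,n'\geq5$, both points have real part at most $7/10$. We first assume that the Mellin transform $\widehat F$ vanishes to order two at $s_0$ and at $s_0'$.

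By the reciprocity law, $(b/a)=(a/b)e(a,b)$ for coprime $a$ and $b$, where $e(a,b)$ depends only on the classes of $a$ and $b$ in $K_S^\times/K_S^{\times n}$. So \eqref{twisted} gives
\begin{equation}\label{split}
\Psi(ab)g(ab)=g(a)\,\Psi_a(b)g(b)\Big(\frac ab\Big)^2,\qquad\Psi_a(b)=\Psi(ab)e(a,b).
\end{equation}
The functions $\Psi_a$ are admissible, and there are only finitely many of them. For squarefree $a$ the symbol $(a/\cdot)^2$ is a Hecke character modulo $\ff a$ of trivial infinity type, with $\ff$ fixed.

We insert $\Lambda(c)=\sum_{ab=c}\mu(a)\log\n b$. Put $\theta=1/(54n)$ and $X_0=X^{1/3+\theta}$. For large $X$ the sum splits into three disjoint ranges.

\emph{The range $\n a\leq X_0$.} We write $\log\n b=\log(X/\n a)+\log(\n(ab)/X)$. The Mellin transforms of $F$ and $F\log$ both vanish at $s_0$. By \eqref{split}, the $b$-sum is a combination of Mellin integrals of $D(s,\chi\cdot(a/\cdot)^2,\Psi_a)$. Lemma \ref{strip} allows us to move the contour to $\Re s=1/2$, and no residue occurs. By Corollary \ref{cor1} this range contributes
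\[
\ll X^\eps\sum_{\n a\leq X_0}\Big(\frac X{\n a}\Big)^{1/2}\n a^{\frac12-\frac1{8n}}\ll X^{\frac12+\eps}X_0^{1-\frac1{8n}}.
\]

\emph{The range $\n b\leq X_0$.} We use \eqref{split} with $a$ and $b$ exchanged, and then \eqref{parity}. The $a$-sum becomes a Mellin integral of Kubota's series of order $n'\leq2n$, twisted by $\chi\xi\cdot(b/\cdot)^2$. The same argument bounds this range by $X^{1/2+\eps}X_0^{1-1/(16n)}$. So the first two ranges together contribute
\[
\ll X^{\frac56+\theta-\frac1{48n}+\eps}=X^{\frac56-\frac1{432n}+\eps}.
\]

\emph{The range $\n a,\n b>X_0$.} We split into dyadic intervals $\n a\asymp A$ and $\n b\asymp B$ with $AB\asymp X$, and into finitely many classes on which $\Psi_a(b)$ is constant. We separate the variables in $F$ by Mellin inversion. The symbol $(a/b)^2$ has order $k=n/\gcd(n,2)$, and $k\geq4$ by our hypothesis on $n$. Suppose that $A\leq B$; the other case is symmetric. The bracket in \eqref{sieve} is then
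\[
\ll B+X^{1-\frac1k}A^{-1+\frac3k}\ll X^{\frac23-\frac\theta4}.
\]
By the Cauchy--Schwarz inequality this range contributes $\ll X^{5/6-\theta/8+\eps}$.

Altogether $\mathcal S_F(X)\ll X^{\sigma_0+\eps}$ with $\sigma_0=5/6-1/(432n)$. For $F$ supported in a fixed interval, the implied constant is bounded by a fixed $C^j$-norm of $F$.

It remains to remove the condition on $\widehat F$. Let $\mathcal P(s)=\sum\Lambda(c)\Psi(c)g(c)\chi(c)\n c^{-s}$. Fix a non-zero $F_1\in C_c^\infty(0,\infty)$ with $F_1\geq0$. For $t\in\R$ define $F^{t}$ by
\[
\widehat{F^{t}}(s)=(s-s_0)^2(s-s_0')^2\widehat F_1(s-it).
\]
By what we have shown, the function
\[
\mathcal P(s)\widehat{F^{t}}(s)=\int_0^\infty\mathcal S_{F^{t}}(X)X^{-s-1}dX
\]
is holomorphic in $\Re s>\sigma_0$, and it is $\ll(1+|t|)^{O(1)}$ for $\sigma_0+\eps\leq\Re s\leq2$. In this strip $\widehat{F^{t}}(\sigma+it)\gg1$. Hence $\mathcal P$ is holomorphic and of polynomial growth there. The corollary follows for every $F$ by Mellin inversion.
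\end{proof}

\section*{Appendix}

We verify that for $G=SL_2$ the series \eqref{defZ} are Kubota's series; compare \cite{KP}. Let $\alpha$ be the positive root. Take $w_0=w_\alpha(-1)$, and let $\psi$ come from the additive character in the definition of $g$. Write $h_v$ for $h_\alpha$ at the place $v$, and put $h_S=\prod_{v\in S}h_v$.

By \eqref{steinberg}, we have $t(u_\alpha(x))=\prod h_v(1/x)$, the product being over those $v\notin S$ with $|x|_v>1$. The set of $x$ with $\fc(u_\alpha(x))=(c)$ is the union of the cosets of $a/c$ modulo $\prod_{v\notin S}\oh_v$, where $a$ runs through $(\oh_S/c)^\times$. For $v\mid c$ the element $a$ is a unit. So the formula for the tame Hilbert symbol gives
\[
t(u_\alpha(a/c))=\Big(\frac ac\Big)^{\pm1}\prod_{v\notin S}h_v(c)
\]
modulo $\prod_{v\notin S}T(\oh_v)$. The sign depends only on conventions. We make it positive by inverting, if necessary, the embedding of $\mu_n$ that defines genuine functions.

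The product of $h_v(c)$ over all places lies in $T(K)$, and the additive character is trivial on $K$. Therefore
\[
H((c))=\Psi(c)g(c),\qquad\Psi(y)=\vartheta(h_S(y)^{-1}).
\]
Since $\oh_S$ is principal, restriction to the places in $S$ identifies the functions $\vartheta$ with the smooth genuine functions on the cover of $T(K_S)$ that are invariant under $T(K_\infty)$ and left invariant under $h_S(\oh_S^\times)$. By \eqref{steinberg} and the reciprocity law, the last condition says that $\Psi(\epsilon c)(\epsilon/c)=\Psi(c)$. Hence every admissible $\Psi$ occurs.

\begin{thebibliography}{BBCFH}

\bibitem[Bl1]{Bl1} V. Blomer, \emph{Subconvexity for a double Dirichlet series}, Compos. Math. \textbf{147} (2011), 355--374.

\bibitem[Bl2]{Bl2} V. Blomer, \emph{Density theorems for $GL(n)$}, Invent. Math. \textbf{232} (2023), 783--811.

\bibitem[BGL]{BGL} V. Blomer, L. Goldmakher, B. Louvel, \emph{$L$-functions with $n$-th order twists}, Int. Math. Res. Not. 2014, no. 7, 1925--1955.

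\bibitem[BBCFH]{BBCFH} B. Brubaker, D. Bump, G. Chinta, S. Friedberg, J. Hoffstein, \emph{Weyl group multiple Dirichlet series I}, Proc. Sympos. Pure Math. \textbf{75} (2006), 91--114.

\bibitem[BBF]{BBF} B. Brubaker, D. Bump, S. Friedberg, \emph{Weyl group multiple Dirichlet series, Eisenstein series and crystal bases}, Ann. of Math. \textbf{173} (2011), 1081--1120.

\bibitem[Ch]{Ch} Y. Chen, \emph{Eisenstein series on metaplectic covers and multiple Dirichlet series I: the untwisted case}, arXiv:2411.13143.

\bibitem[CG]{CG} G. Chinta, P. Gunnells, \emph{Constructing Weyl group multiple Dirichlet series}, J. Amer. Math. Soc. \textbf{23} (2010), 189--215.

\bibitem[Da]{Da} A. Dahl, \emph{Subconvexity for a double Dirichlet series and non-vanishing of $L$-functions}, arXiv:1511.00071.

\bibitem[DDHL]{DDHL} C. David, A. Dunn, A. Hamieh, H. Lin, \emph{Quartic Gauss sums over primes and metaplectic theta functions}, arXiv:2306.11875.

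\bibitem[dF]{dF} A. de Faveri, \emph{Optimal large sieve for fixed order characters}, arXiv:2610.04045.

\bibitem[DR]{DR} A. Dunn, M. Radziwi{\l}{\l}, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, Ann. of Math. \textbf{200} (2024), 967--1057.

\bibitem[GG]{GG} W. T. Gan, F. Gao, \emph{The Langlands--Weissman program for Brylinski--Deligne extensions}, Ast\'erisque \textbf{398} (2018), 187--275.

\bibitem[Ga]{Ga} F. Gao, \emph{The Gindikin--Karpelevich formula and constant terms of Eisenstein series for Brylinski--Deligne extensions}, arXiv:1410.7624.

\bibitem[GL]{GL} S. Gelbart, E. Lapid, \emph{Lower bounds for $L$-functions at the edge of the critical strip}, Amer. J. Math. \textbf{128} (2006), 619--638.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{Kummer's conjecture for cubic Gauss sums}, Israel J. Math. \textbf{120} (2000), 97--124.

\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53, 2004.

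\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995), 301--320.

\bibitem[JN]{JN} S. Jana, P. Nelson, \emph{Analytic newvectors for $GL_n(\R)$}, arXiv:1911.01880.

\bibitem[KP]{KP} D. Kazhdan, S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES \textbf{59} (1984), 35--142.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[Mat]{Mat} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. \textbf{2} (1969), 1--62.

\bibitem[Mc]{Mc} P. McNamara, \emph{Principal series representations of metaplectic groups over local fields}, Progr. Math. \textbf{300} (2012), 299--327.

\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Mathematics 113, 1995.

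\bibitem[OA1]{OA1} OpenAI, \emph{An unconditional first moment for cubic Gauss sums}, preprint, 2026.

\bibitem[OA2]{OA2} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026.

\bibitem[Pa]{Pa} S. J. Patterson, \emph{The distribution of general Gauss sums and similar arithmetic functions at prime arguments}, Proc. London Math. Soc. \textbf{54} (1987), 193--215.

\bibitem[PRR]{PRR} Y. Petridis, N. Raulf, M. Risager, \emph{Double Dirichlet series and quantum unique ergodicity of weight one-half Eisenstein series}, Algebra Number Theory \textbf{8} (2014), 1539--1595.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Nonvanishing of $L$-functions on $\Re(s)=1$}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004, 719--732.

\bibitem[Sh]{Sh} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981), 297--355.

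\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[We1]{We1} A. Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. \textbf{73} (1952), 487--495.

\bibitem[We2]{We2} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\end{thebibliography}

\end{document}
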